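\documentclass[10pt,twoside,reqno]{amsart}
\usepackage{amssymb,latexsym,esint}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Minimizers without regular boundary points]{Minimizers of Quasiconvex Functionals\\ without Regular Boundary Points\\ and with Prescribed Singular Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

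\begin{abstract}
We show that partial regularity at the boundary fails for quasiconvex functionals: in every smooth bounded domain of $\R^n$, $n\ge2$, there is a smooth strongly polyconvex Dirichlet problem with polynomial data whose unique minimizer is Lipschitz, smooth in the interior, and singular at every boundary point. We also characterize the compact sets on which the gradient of a minimizer can blow up at the rate $r^{-\alpha}$: they are the sets of Assouad dimension less than $n-2\alpha$. In particular, every uniformly porous compact set is a singular set.
\end{abstract}

\maketitle

\section{\bf Introduction}
\noindent
We ask where the singularities of a minimizer of
\begin{equation*}
\F(u):=\int_{\Omega} f(Du)\,dx, \qquad u:\Omega\to\R^{N},
\end{equation*}
can be located. Throughout, $\Omega\subset\R^n$ is open and bounded, $n\ge2$, and $f:\R^{N\times n}\to\R$ is smooth with bounded second derivatives.

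\begin{defn}
We call $u\in W^{1,2}(\Omega,\R^N)$ a minimizer if it minimizes $\F$ in $u+W^{1,2}_0(\Omega,\R^N)$. A point $x\in\overline\Omega$ is regular if $Du$ has a continuous representative in a neighborhood of $x$ relative to $\overline\Omega$. The points of $\Omega$ which are not regular form the singular set $\Sigma_u$.
\end{defn}

\begin{defn}[Strict quasiconvexity, strong polyconvexity]
The function $f$ is strictly quasiconvex if, for some $\e>0$,
\begin{equation}\label{sqc}
\int_{\R^n}\bigl[f(Z+D\xi)-f(Z)\bigr]\,dx\ge\e\int_{\R^n}|D\xi|^2\,dx
\end{equation}
for every matrix $Z$ and every compactly supported Lipschitz map $\xi$. It is strongly polyconvex if, for some $\e>0$, $f(Z)-\e|Z|^2$ is a convex function of the minors of $Z$.
\end{defn}

\noindent
The second condition implies the first (see \cite{Da}). Evans \cite{Ev} proved that under (\ref{sqc}) the singular set is negligible; see \cite{AF} and \cite{DLSV} for more general growth conditions. For Lipschitz minimizers Kristensen and Mingione \cite{KM1} showed that $\Sigma_u$ is locally uniformly porous. For arbitrary minimizers, De Filippis, Kristensen, Mingione and Strong \cite{DKMS} have recently proved that its Hausdorff dimension is less than $n$. In the opposite direction, convex functionals have homogeneous singular minimizers when $n\ge3$ (\cite{Ne}, \cite{SY}, \cite{MS}), and Guerra and Tione \cite{GT} have just found a Lipschitz minimizer with one singular point for a strongly polyconvex functional in the plane.
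\smallskip

\noindent
Much less is known at the boundary. For strongly convex integrands and smooth data almost every boundary point is regular, by a theorem of Kristensen and Mingione \cite{KM2}; see \cite{DKM} for elliptic systems and \cite{Mi} for the history of the problem. For quasiconvex integrands there are criteria for the regularity of a given boundary point (\cite{Kr}, \cite{Be}, \cite{CC}, and \cite{OSS} for general growth). To our knowledge it has remained open whether even one boundary point must satisfy them. Our first result (Theorem \ref{boundary}) gives a negative answer.

\begin{quote}\it
In every smooth bounded domain there is a smooth strongly polyconvex Dirichlet problem, with a polynomial boundary datum of degree two, whose unique minimizer is Lipschitz, is smooth in $\Omega$, and has no regular boundary point. For every $0<\alpha<\frac12$ one can instead have $|Du|\sim\dist(\cdot,\partial\Omega)^{-\alpha}$.
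\end{quote}

\noindent
Our second result (Theorem \ref{interior}) concerns the interior. It gives a necessary and sufficient condition, and requires no self-similarity or other structure of the set.

\begin{quote}\it
Let $\Sigma\subset\Omega$ be compact and nonempty, and let $\alpha>0$. There is a minimizer of a smooth strongly polyconvex functional with $\Sigma_u=\Sigma$ and $\fint_{\B_r(x)}|Du|^2\sim r^{-2\alpha}$ for $x\in\Sigma$ and small $r$ if and only if the Assouad dimension of $\Sigma$ is less than $n-2\alpha$.
\end{quote}

\noindent
Thus every uniformly porous compact set, for instance the Sierpi\'nski carpet, is the singular set of a minimizer. In view of \cite{KM1} one might expect that this minimizer can be taken Lipschitz. We show that this is false: a Lipschitz minimizer cannot be singular on the product of an $(n-1)$-dimensional ball with the ternary Cantor set (Theorem \ref{lipschitz}).

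\noindent
The second result also produces non-Lipschitz minimizers in the plane, and this has a consequence for asymptotically regular problems. If $f$ is strictly quasiconvex only near infinity, minimizers are locally Lipschitz on an open dense set. This was proved in \cite{SS} in the convex case, in \cite{CPSV} for power growth, and by Isernia, Leone and Verde \cite{ILV} for general growth. Scheven and Schmidt \cite{SS} showed that in the convex case the exceptional set may have positive measure if $n\ge3$, and is empty if $n=2$. We prove that in the quasiconvex case it may contain any nowhere dense compact set, also if $n=2$ (Corollary \ref{asymptotic}).

\noindent
In all our examples $N$ is large and depends on the data. We have no result for small $N$, and we do not characterize singular sets when no rate is prescribed.
\smallskip

\noindent
As in \cite{GT}, we first construct $u$, and then use relations between the minors of $Du$ to find a nonnegative integrand which vanishes on the range of $Du$. In \cite{GT} this range is an explicit torus. Ours is not a manifold and may be unbounded, so in Section 4 we prove a general criterion for cones. In Section 5 we construct a map for which a sum of Jacobians is positive near $\Sigma$. Maps of a related kind on a half space go back to \cite{IVV}, and our oscillations are modelled on the spirals of Nash \cite{Na}. In Section 6 we add components until the criterion is met. They are sums of bumps over a colored Whitney covering, as in Assouad's embedding theorem \cite{As}, and they make the local shape of $u$ readable from the value of $Du$. Bumps have compact support, which conflicts with unique continuation. We resolve this with a compactly supported solution of a smooth elliptic system, a phenomenon discovered by Pli\'s \cite{Pl}; the version we need is proved in Section 3.

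\section{\bf Definitions and assumptions}
\noindent
We write $c,C$ for positive constants whose value may vary, and $g_1\sim g_2$ for $cg_1\le g_2\le Cg_1$. Open balls are denoted by $\B_r(x)$, with $\B_r=\B_r(0)$, and $\langle Z\rangle:=(1+|Z|^2)^{1/2}$. We identify $\C$ with $\R^2$.

\subsection{Minors and positive cones}
We denote by $\M$ the space of linear combinations of the $2\times2$ minors of a matrix, whose size will be clear from the context. If $q\in\M$ and $P_1,P_2$ are fixed matrices, then $X\mapsto q(P_1XP_2)$ belongs to $\M$. A real-valued function is polyconvex exactly when it is a supremum of affine functions of the minors. This class is stable under translations, sums, averages and finite-valued suprema, and its members are continuous and convex along rank-one lines (see \cite{Da}).

\begin{defn}
A cone is a set $S$ of matrices with $sS\subset S$ for all $s\ge0$. It is positive if there is $q\in\M$ such that $q(X)\ge|X|^2$ for all $X\in S$.
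\end{defn}

\subsection{Porous sets}
Let $\Sigma\subset\R^n$ be compact and nonempty, and set $d:=\dist(\cdot,\Sigma)$. The Assouad dimension $\dim_A\Sigma$ is the infimum of those $s$ for which $\Sigma\cap\B_r(x)$ can be covered by $C(r/\rho)^s$ balls of radius $\rho$, uniformly in $x$ and $0<\rho\le r$. If $\dim_A\Sigma<n-\kappa$, then
\begin{equation}\label{vol}
|\{d<\rho\}\cap\B_r(x)|\le C(\rho/r)^{\kappa}r^n\qquad\mbox{for } x\in\R^n,\ 0<\rho\le r.
\end{equation}
The set $\Sigma$ is uniformly porous if every ball of radius $r$ contains a ball of radius $cr$ disjoint from $\Sigma$. This is equivalent to $\dim_A\Sigma<n$ (see \cite{Lu}).

\subsection{Assumptions}
Our integrands will have the following properties:
\begin{itemize}
\item[$(\mathcal H1)$] $f\in C^\infty(\R^{N\times n})$ and $|D^jf(Z)|\le C_j\langle Z\rangle^{2-j}$ for every $j\ge0$;
\smallskip
\item[$(\mathcal H2)$] $f(Z)\ge c\langle Z\rangle^2$;
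\smallskip
\item[$(\mathcal H3)$] $f$ is strongly polyconvex.
\end{itemize}
They imply the hypotheses of \cite{Ev} and \cite{DKMS} with $p=2$, and those of \cite{ILV} with $\varphi(t)=t^2$. We shall use three classical facts, for which we refer to \cite{Ev} and to Chapters 6 and 9 of \cite{Gi}.

\begin{thm}\label{known}
Let $f$ satisfy $(\mathcal H1)$--$(\mathcal H3)$, let $u$ be a minimizer, and let $\B_{2r}(x)\subset\Omega$.
\begin{itemize}
\item[(i)] For every affine map $\ell$ we have $\int_{\B_r(x)}|Du-D\ell|^2\le Cr^{-2}\int_{\B_{2r}(x)}|u-\ell|^2$.
\item[(ii)] For every $L$ there is $\e_0=\e_0(f,L)>0$ such that $x$ is regular whenever $|Du|\le L$ in $\B_r(x)$ and $\fint_{\B_r(x)}|Du-Z|^2<\e_0$ for some matrix $Z$.
\item[(iii)] There is $s>1$ such that $\bigl(\fint_{\B_r(x)}|Du|^{2s}\bigr)^{1/s}\le C\fint_{\B_{2r}(x)}(1+|Du|^2)$.
\end{itemize}
Here $C$ and $s$ depend only on $f$.
\end{thm}

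\section{\bf Technical Lemmas}

\begin{lem}\label{pos}
Let $S$ be a closed cone.
\begin{itemize}
\item[(i)] If $q\in\M$ is nonnegative on $S$ and $S\cap\{q=0\}$ is positive, then $S$ is positive.
\item[(ii)] Suppose that a given block of rows of $X$ lies in a fixed positive subspace for all $X\in S$. If the cone of those $X\in S$ for which this block vanishes is positive, then $S$ is positive.
\item[(iii)] If $J\in\R^{M\times M}$ has no real eigenvalue and $\xi_1,\xi_2\in\R^n$ are independent, then the subspace $\{Jb\otimes\xi_1+b\otimes\xi_2: b\in\R^M\}$ is positive.
\end{itemize}
\end{lem}

\begin{proof}
Let $q'\in\M$ be positive on the unit sphere of $S\cap\{q=0\}$. By compactness, $q'+\Lambda q$ is positive on the unit sphere of $S$ for large $\Lambda$. This proves (i), and (ii) is a special case.

In (iii) we may take $\xi_1=e_1$ and $\xi_2=e_2$. For each skew matrix $P$, the form $b\cdot PJb$ is then the restriction of an element of $\M$. Suppose that none of these forms is positive definite. By separation there is a symmetric positive semidefinite $T\neq0$ with $\operatorname{tr}(PJT)=0$ for all skew $P$, that is, $JT=TJ^{t}$. Then $J$ preserves the range of $T$, and is self-adjoint there for the scalar product $(Tb,Tb'):=b\cdot Tb'$. Hence $J$ has a real eigenvalue, a contradiction.
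\end{proof}

\noindent
We fix the polynomial map
$$
H(y):=\bigl(y,\,(y_1+\ii y_2)^2,\dots,(y_1+\ii y_n)^2\bigr),\qquad y\in\R^n .
$$
Write $DH(y)=H_0+\sum_k y_kH_k$, and let $L_H$ be the span of $H_0,\dots,H_n$. At the matrix $\sigma H_0+\sum_k b_kH_k$ a suitable sum of $n$ minors equals $\sigma^2+4\sum_{k\ge2}(b_1^2+b_k^2)$. Therefore $L_H$ is positive, and $\sigma$ and $\sigma y$ are linear functions of the matrix $\sigma DH(y)$.

\noindent
The next lemma is an example of non-uniqueness of the type found in \cite{Pl}. We give a proof because we need a periodic solution with no zeros for $t>0$.

\begin{lem}\label{plis}
There are $M\in\mathbb N$, $t_0>0$, smooth real $M\times M$ matrices $J(t)$, $Q(t,\theta)$ and a smooth $\R^M$-valued map $W(t,\theta)$, defined for $|t|<t_0$ and $\theta\in\R/2\pi\mathbb Z$, such that $J(t)$ has no real eigenvalue,
$$
\partial_tW=J\,\partial_\theta W+QW,
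$$
and $W(t,\theta)=0$ if and only if $t\le0$.
\end{lem}

\begin{proof}
The function $\Psi(s):=\int_\R\exp(\ii s\xi-\xi^4/4)\,d\xi$ satisfies $\Psi'''=s\Psi$ and $\Psi(0)>0$. Moreover,
\begin{equation}\label{airy}
|\Psi^{(l)}(s)|\le C_l\,e^{-c|s|^{4/3}},\qquad |\Psi(s)|+|\Psi'(s)|+|\Psi''(s)|\ge c\,e^{-C|s|^{4/3}} .
\end{equation}
The first bound follows by moving the path of integration to $\operatorname{Im}\xi=\frac12|s|^{1/3}\operatorname{sign}s$. The second follows from Gronwall's lemma, since $Y:=(\langle s\rangle^{2/3}\Psi,\langle s\rangle^{1/3}\Psi',\Psi'')$ satisfies $|Y'|\le C\langle s\rangle^{1/3}|Y|$.

For an integer $j\ge1$ put
$$
s_j:=j^3t-j^2,\qquad E_j:=\exp\Bigl(-\frac{j^3}{3}+j^4\Bigl(t-\frac1j\Bigr)+\ii j^4\theta\Bigr).
$$
Let $U^j(t,\theta)\in\C^{12}$ have the components $U_{\mu,\nu}:=j^{\nu-\mu}E_j\Psi^{(\mu)}(s_j)$, where $0\le\mu\le2$ and $0\le\nu\le3$. The operator $\mathcal D:=\partial_t+\ii\partial_\theta$ annihilates $E_j$, and $\mathcal L:=-\ii\partial_\theta$ multiplies it by $j^4$. Hence
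\begin{align*}
\mathcal DU_{\mu,\nu}&=\mathcal LU_{\mu+1,\nu} &&(\mu=0,1),\\
\mathcal DU_{2,\nu}&=t\,\mathcal LU_{0,\nu}-\mathcal LU_{0,\nu-1} &&(\nu=1,2,3),\\
\mathcal DU_{2,0}&=t\,\mathcal LU_{0,0}-U_{0,3}.
\end{align*}
So all the $U^j$ solve one and the same system
\begin{equation}\label{sys}
\partial_tU=J(t)\partial_\theta U+Q_0U,\qquad J(t)=-\ii(I+N_0+tN_1),
\end{equation}
with constant matrices $N_0,N_1,Q_0$. The matrix $N_0$ is nilpotent, being strictly triangular when the components are ordered by $\mu-3\nu$. Thus for small $|t|$ the eigenvalues of $J(t)$, regarded as a real matrix, are close to $\pm\ii$.

Let $m$ be a large integer, and let $\vartheta\in C_c^\infty(-2m,2m)$ equal $1$ on $[-m,m]$. We define $W$ with values in $(\C^{12})^{4m}$. For $t\le0$ it vanishes, and for $t>0$ its $k$-th block is
$$
\sum_{j\equiv k \ (\mathrm{mod}\ 4m)}\vartheta(j-1/t)\,U^j .
$$
For each $t$ this sum has at most one nonzero term. In what follows $t>0$ is small, depending on $m$. The function $\log|E_j|$ is the tangent line to $-1/(3t^3)$ at $t=1/j$. Consequently, for $|j-1/t|\le2m$,
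$$
\log|E_j|=-\frac1{3t^3}+O(t^{-1}),\qquad s_j=(1+o(1))\,\frac{j-1/t}{t}.
$$
Taking the integer $j$ closest to $1/t$ and using (\ref{airy}), we get
$$
|W|\ge\exp\Bigl(-\frac{1}{3t^3}-C_*t^{-4/3}\Bigr),
$$
with $C_*$ independent of $m$. If $m\le|j-1/t|\le2m$, the derivatives of order $l$ of the $j$-th term are bounded by
$$
C_l\exp\Bigl(-\frac{1}{3t^3}-c_*m^{4/3}t^{-4/3}\Bigr),
$$
with $c_*>0$ independent of $m$ and $l$. We fix $m$ with $c_*m^{4/3}\ge C_*+1$, so that this is at most $C_le^{-1/t}|W|$. The terms with $|j-1/t|<m$ solve (\ref{sys}), and so satisfy $|D^lU^j|\le C_lt^{-4l}|U^j|\le C_lt^{-4l}|W|$.

Let $J$ and $Q_0$ act on each block, and put $\mathcal E:=\partial_tW-J\partial_\theta W-Q_0W$. We have shown that
$$
|D^lW|\le C_lt^{-4l}|W|,\qquad |D^l\mathcal E|\le C_le^{-1/t}|W| .
$$
Also $|W|\le e^{-1/t}$. Therefore $W$ and the real matrix $\mathcal E\otimes W/|W|^2$ extend smoothly by zero to $t\le0$, and we take $Q:=Q_0+\mathcal E\otimes W/|W|^2$.
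\end{proof}

\begin{lem}\label{bump}
For every $R>0$ there are $w\in C_c^\infty(\R^n,\R^{3M})$ and linear maps $\A(y)$ defined on $\R^{3M\times n}$, depending smoothly on $y\in\R^n$, such that $Dw\ne0$ on $\overline{\B}_R$ and, for all $y\in\R^n$,
$$
\A(y)Dw(y)=0\qquad\mbox{and}\qquad\ker\A(y)\mbox{ is positive}.
$$
\end{lem}

\begin{proof}
Let $(\rho,\theta)$ be polar coordinates in the plane of $(y_1,y_2)$. Fix $0<t_1<\min\{t_0,\frac18\}$, and put
$$
t(y):=t_1-(\rho-1)^2-y_3^2-\dots-y_n^2 .
$$
Let $w_0(y):=W(t(y),\theta)$ where $t(y)>0$, and $w_0:=0$ elsewhere. Then $w_0\in C_c^\infty(\R^n,\R^M)$.

On each of the open sets $\{|t|<t_1\}$, $\{t>0\}$, $\{t<0\}$ there are positive subspaces $L_0(y)$ and linear maps $T(y)$, smooth in $y$, such that $Dw_0-Tw_0\in L_0$. On the first set $Dt$ and $D\theta$ are independent, and by Lemmas \ref{plis} and \ref{pos}(iii) we may take $L_0=\{Jb\otimes Dt+b\otimes D\theta: b\in\R^M\}$ and $Tb=Qb\otimes Dt$. On the second we take $L_0=\{0\}$ and $Tb=(w_0\cdot b)|w_0|^{-2}Dw_0$. On the third we take $L_0=\{0\}$ and $T=0$.

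Now let $w:=(w_0,y_1w_0,y_2w_0)$. On each of the three sets, $Dw(y)$ belongs to the smoothly varying subspace
$$
L(y):=\bigl\{(X,\ y_1X+b\otimes e_1,\ y_2X+b\otimes e_2): b\in\R^M,\ X-T(y)b\in L_0(y)\bigr\}.
$$
Row operations produce the blocks $b\otimes e_1$ and $b\otimes e_2$, so some element of $\M$ equals $|b|^2$ on $L(y)$. Where $b=0$, the first block lies in $L_0(y)$ and determines the others. By Lemma \ref{pos}, $L(y)$ is positive.

Multiply the three orthogonal projections onto the spaces $L(y)^\perp$ by a subordinate partition of unity, and let $\A(y)$ be the resulting triple of linear maps. It annihilates $Dw(y)$, and its kernel is contained in one of the spaces $L(y)$. Finally, $Dw\ne0$ wherever $w_0\neq0$. After a translation and a dilation of the variable, this set contains $\overline\B_R$.
\end{proof}

\section{\bf Construction of the integrand}

\noindent
For a closed cone $K\subset\R^{N\times n}$ let $\widehat K:=\{(t,B): t\ge0,\ B\in K,\ t^2+|B|^2=1\}$.

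\begin{defn}
A closed cone $K$ is rigid if the following conditions hold.
\begin{itemize}
\item[$(\mathcal R1)$] $K$ is positive.
\item[$(\mathcal R2)$] If $Z$ is a matrix and $\lambda$ is a finite positive measure on $\widehat K$ with
\begin{equation}\label{mom}
\int t^2\,d\lambda=1,\qquad\int tB\,d\lambda=Z,\qquad\int q(B)\,d\lambda=q(Z)\quad\forall q\in\M,
\end{equation}
then $Z\in K$.
\item[$(\mathcal R3)$] $K$ is the zero set of a function $G\ge0$, positively $2$-homogeneous and smooth away from the origin, such that for each $A\in K\setminus\{0\}$ the cone
$$
S_A:=\{B-tA: B\in K,\ t\ge0\}\cup\ker D^2G(A)
$$
is positive.
\end{itemize}
\end{defn}

\begin{prop}\label{integrand}
Let $K$ be a rigid cone. Then there are $f_0\ge0$ and $q_0\in\M$ such that $f:=f_0+q_0+1$ satisfies $(\mathcal H1)$--$(\mathcal H3)$ and
$$
K\cap\{|Z|\ge1\}\subset\{f_0=0\}\subset K .
$$
\end{prop}

\begin{proof}
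For $\e>0$ let $\mathcal P_\e$ be the set of functions $P=\e|\cdot|^2+q+\ell$, with $q\in\M$ and $\ell$ affine, such that $P\le G$ everywhere. We proceed in four steps.
\smallskip

{\it Step 1}: minorants near $K$. Let $A\in K\setminus\{0\}$, and let $q\in\M$ satisfy $q(X)\ge|X|^2$ on $S_A$. We claim that, for some integer $j\ge1$,
$$
jG(B)+q(B-A)\ge j^{-1}|B-A|^2\qquad\mbox{for all }B.
$$
Otherwise this fails at points $B_j$, and we may assume that $(B_j-A)/|B_j-A|\to X$. Then $|X|=1$, $q(X)\le0$, and $G(B_j)/|B_j-A|^2\to0$. Along a subsequence there are three cases. If $B_j\to A$, then $X\in\ker D^2G(A)$. If $B_j\to B\ne A$, then $B\in K$. If $|B_j|\to\infty$, then $X\in K$. In each case $X\in S_A$, a contradiction.

Dividing $q$ by $j$, we obtain $G(B)+q(B-A)\ge2c|B-A|^2$ for some $c>0$. It follows that, for all $Z$ near $A$ and all $B$,
\begin{equation}\label{touch}
G(B)-G(Z)-DG(Z)(B-Z)+q(B-Z)\ge c|B-Z|^2 .
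\end{equation}
Indeed, $D^2G+D^2q\ge2c$ in a ball around $A$, and Taylor's formula gives (\ref{touch}) for $Z,B$ in this ball. For $B$ outside the ball, the left-hand side divided by $|B-Z|^2$ converges uniformly in $B$ as $Z\to A$. By (\ref{touch}), for each $Z$ near $A$ there is $P\in\mathcal P_c$ with $P(Z)=G(Z)$.
\smallskip

{\it Step 2}: minorants away from $K$. Let $Z\notin K$. Consider the functions $t\,\ell(B-tZ)+q(B)-t^2q(Z)$ on $\widehat K$, with $\ell$ linear and $q\in\M$. If none of them is strictly positive, by separation some probability measure on $\widehat K$ annihilates them all. By $(\mathcal R1)$ it is not concentrated on $\{t=0\}$. A multiple of it then satisfies (\ref{mom}), contrary to $(\mathcal R2)$.

So one of these functions is positive on $\widehat K$. Adding a large multiple $\Lambda G(B)$ makes it positive on the whole hemisphere $\{t\ge0,\ t^2+|B|^2=1\}$. By homogeneity, for some $c>0$,
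$$
G(B)\ge c(1+|B|^2)-\Lambda^{-1}\bigl(\ell(B-Z)+q(B)-q(Z)\bigr)\qquad\mbox{for all }B.
$$
The right-hand side is an element of $\mathcal P_c$ which is positive near $Z$.
\smallskip

{\it Step 3}: the envelope. If $P\in\mathcal P_c$ and $\e<c$, then $P-(c-\e)|\cdot-Z|^2$ belongs to $\mathcal P_\e$ and has the same value at $Z$. By compactness of the unit sphere we can therefore fix one $\e>0$ that works in Steps 1 and 2 for all $|Z|=1$. Put $F:=\sup\mathcal P_\e$. Then $F$ is positively $2$-homogeneous, $F-\e|\cdot|^2$ is polyconvex, and $0\le F\le G$. Moreover, $F>0$ outside $K$, and $F=G$ on an open conical neighborhood $U$ of $K\setminus\{0\}$. By $(\mathcal R1)$ and compactness there is $q_0\in\M$ with
\begin{equation}\label{coer}
F(Z)+q_0(Z)\ge c|Z|^2 .
\end{equation}

As for other envelopes (compare \cite{BKK}), $D^2F$ is bounded. To see this, let $D^2G\le\Lambda$. If $P_1,P_2\in\mathcal P_\e$, then $\frac12\bigl(P_1(\cdot+X)+P_2(\cdot-X)-\Lambda|X|^2\bigr)\in\mathcal P_\e$. Thus
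$$
F(Z+X)+F(Z-X)-2F(Z)\le\Lambda|X|^2 .
$$
So $\Lambda-D^2F$ is positive semidefinite in the sense of distributions. Its diagonal entries are at most $\Lambda$, by rank-one convexity, and hence all its entries are bounded.
\smallskip

{\it Step 4}: smoothing. Let $\rho$ be a standard even mollifier on $\R^{N\times n}$, and for small $\delta>0$ put
$$
\Phi(Z,s):=\int F(Z+sY)\rho(Y)\,dY,\qquad f_\delta(Z):=\Phi(Z,\delta\langle Z\rangle).
$$
The function $\Phi$ is smooth for $s>0$ and $2$-homogeneous in $(Z,s)$, so $f_\delta$ satisfies $(\mathcal H1)$. Since $D^2F$ is bounded and $\rho$ is even,
\begin{equation}\label{Phi}
|D^2\Phi|\le C,\qquad|\partial_s\Phi|\le Cs,\qquad|\partial_sD_Z^2\Phi|\le C/s .
\end{equation}
In particular,
\begin{equation}\label{fd}
|f_\delta-F|\le C\delta^2\langle Z\rangle^2,\quad |Df_\delta-DF|\le C\delta\langle Z\rangle,\quad |D^2f_\delta(Z)-D_Z^2\Phi(Z,\delta\langle Z\rangle)|\le C\delta .
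\end{equation}

Fix $Z_0$, and put $g:=f_\delta-\Phi(\cdot,\delta\langle Z_0\rangle)$, so that $g(Z_0)=0$. We claim that
\begin{equation}\label{g}
|g(Z)-Dg(Z_0)(Z-Z_0)|\le C\delta|Z-Z_0|^2 .
\end{equation}
For $|Z-Z_0|\le\delta\langle Z_0\rangle$ we have $|D^2g|\le C\delta$, by (\ref{Phi}) and (\ref{fd}). For the other $Z$ we use the bounds $|g(Z)|\le C\delta^2(\langle Z_0\rangle+|Z-Z_0|)|Z-Z_0|$ and $|Dg(Z_0)|\le C\delta^2\langle Z_0\rangle$, which follow from (\ref{Phi}). This proves (\ref{g}). Now $\Phi(\cdot,s)-\e|\cdot|^2$ is polyconvex for each $s$. For small $\delta$, (\ref{g}) therefore shows that $f_\delta-\frac{3\e}4|\cdot|^2$ has a polyconvex minorant touching it at $Z_0$. As $Z_0$ is arbitrary, this function is polyconvex.

Choose a smooth $\chi$ with $0\le\chi\le1$ which is $0$-homogeneous for $|Z|\ge1$, equals $1$ on $K\cap\{|Z|\ge1\}$, and has support in $U\cap\{|Z|\ge\frac12\}$. Set
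$$
f_0:=\chi F+(1-\chi)f_\delta=f_\delta+\chi(F-f_\delta).
$$
Since $F=G$ in $U$, the function $f_0$ satisfies $(\mathcal H1)$. For the same reason, (\ref{fd}) gives $|D^2(\chi(F-f_\delta))|\le C\delta$ when $\delta$ is small. Thus $f_0-\frac\e2|\cdot|^2$ is polyconvex for small $\delta$. Condition $(\mathcal H2)$ follows from (\ref{coer}) and (\ref{fd}). Finally, $F$ and $f_\delta$ are nonnegative and are positive outside $K$, while $f_0=F=0$ on $K\cap\{|Z|\ge1\}$.
\end{proof}

\section{\bf Positive sums of Jacobians}

\noindent
In this section and the next, $\Sigma\subset\overline\Omega$ is a nonempty compact set of measure zero, $\alpha\ge0$, and
$$
d:=\dist(\cdot,\Sigma),\qquad a:=d^{-\alpha}.
$$

\begin{defn}
The triple $(\Omega,\Sigma,\alpha)$ is admissible if $a\in L^2(\Omega)$ and there are $Y_k\in C_c^\infty(\R^n,\R^n)$ and $\chi_k\in C_c^\infty(\R^n)$, $k\ge0$, with the following properties.
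\begin{itemize}
\item[$(\mathcal A1)$] $\chi_k=1$ on $\supp Y_k$, and $\supp\chi_k\subset\{d\le2^{2-k}\}$. If $\alpha=0$, then also $\supp\chi_k\subset\{d\ge2^{-2-k}\}$.
\item[$(\mathcal A2)$] $|D^l\chi_k|\le C2^{lk}$ and $|D^lY_k|\le C2^{(2\alpha-1+l)k}$ for $l=0,1,2$.
\item[$(\mathcal A3)$] $\sum_k\dive Y_k\ge ca^2$ in $\Omega_0:=\Omega\cap\{0<d<d_0\}$, for some $d_0>0$.
\end{itemize}
\end{defn}

\noindent
We turn these divergences into a sum of Jacobians of a map $v$. The map $v$ need not be small near $\Sigma$, but its main oscillations are shared by a map $\zeta$ with $|\zeta|\le Cad$.

\begin{lem}\label{jac}
Let $(\Omega,\Sigma,\alpha)$ be admissible. There are smooth maps $v,\zeta$ from $\R^n\setminus\Sigma$ to a Euclidean space, a form $\omega\in\M$, and a nonnegative quadratic form $\N$ on pairs of matrices, such that
\begin{align}
&|Dv|+d|D^2v|+d^{-1}|\zeta|+|D\zeta|+d|D^2\zeta|\le Ca,\label{vb}\\
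&\omega(X)\le\N(X,0)\quad\mbox{for every matrix }X,\label{N1}\\
&\omega(Dv)\ge\N(Dv,D\zeta)+ca^2\quad\mbox{in }\Omega_0.\label{N2}
\end{align}
Moreover $v\in W^{1,2}(\Omega)$, and $v\in W^{1,2}_0(\Omega)$ if all $\chi_k$ are supported in $\Omega$.
\end{lem}

\begin{proof}
Let $T$ be a large integer. Until $T$ is fixed, the constants do not depend on it. For $x\notin\Sigma$ let $I(x):=\{k: x\in\supp\chi_k\}$. By $(\mathcal A1)$,
\begin{equation}\label{sums}
\sum_{k\in I(x)}2^{\alpha k}\le Ca(x),\qquad\sum_{k\in I(x),\ 2^kd(x)\le2^{2-T}}2^{\alpha k}\le\e_T\,a(x),
\end{equation}
where $\e_T\to0$ as $T\to\infty$. Indeed, for $\alpha>0$ these are geometric sums, and for $\alpha=0$ the second sum is empty when $T>4$.

For each $\nu\in\{1,\dots,n\}$ choose an index $\nu'\ne\nu$. For complex functions $\varphi,\psi$ put
$$
\mathcal J_\nu(\varphi,\psi):=\operatorname{Im}\bigl(\partial_\nu\overline\varphi\,\partial_{\nu'}\psi-\partial_{\nu'}\overline\varphi\,\partial_\nu\psi\bigr).
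$$
This is a difference of two minors of $D(\varphi,\psi)$. For real functions $g,h$ and a real constant $\mu$, a direct computation gives
$$
\mathcal J_\nu\bigl(ge^{\ii\mu x_{\nu'}},he^{\ii\mu x_{\nu'}}\bigr)=\mu\,\partial_\nu(gh).
$$
Hence the functions
$$
\varphi_{k,\nu}:=2^{-\frac T2-\alpha k}\,Y_k^\nu\,e^{\ii2^{k+T}x_{\nu'}},\qquad\psi_{k,\nu}:=2^{-\frac T2+(\alpha-1)k}\,\chi_k\,e^{\ii2^{k+T}x_{\nu'}}
$$
satisfy $\mathcal J_\nu(\varphi_{k,\nu},\psi_{k,\nu})=\partial_\nu Y_k^\nu$. By $(\mathcal A2)$, the pair $z_{k,\nu}:=(\varphi_{k,\nu},\psi_{k,\nu})$ obeys
\begin{equation}\label{z}
2^k|z_{k,\nu}|+|\partial_\nu z_{k,\nu}|\le C2^{-T/2}2^{\alpha k},\qquad|\partial_{\nu'}z_{k,\nu}|\le C2^{T/2}2^{\alpha k}.
\end{equation}

Let $\kappa_j$ be a smooth cut-off which equals $1$ on $\{d\le2^{-j}\}$, is supported in $\{d\le2^{2-j}\}$, and satisfies $|D^l\kappa_j|\le C_l2^{lj}$. We define $v$ and $\zeta$ by their blocks
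$$
v_{e,\nu}:=\sum_{k\equiv e\ (\mathrm{mod}\ T)}z_{k,\nu},\qquad\zeta_{e,\nu}:=\sum_{k\equiv e\ (\mathrm{mod}\ T)}(1-\kappa_{k+T})z_{k,\nu},
$$
where $0\le e<T$ and $1\le\nu\le n$. We define $\omega$ by $\omega(Dv):=\sum_{e,\nu}\mathcal J_\nu(v_{e,\nu})$.

In this sum the diagonal terms add up to $\sum_k\dive Y_k$. A mixed term has indices $k,k'\in I(x)$ with $k'\ge k+T$, so that $2^kd(x)\le2^{2-T}$. By (\ref{z}) it is at most $C2^{\alpha k}2^{\alpha k'}$ in absolute value. Thus (\ref{sums}) and $(\mathcal A3)$ give
$$
\omega(Dv)\ge(c-C\e_T)a^2\qquad\mbox{in }\Omega_0 .
$$

Given a matrix $X$ of the size of $Dv$, let $X'$ collect column $\nu$ of each block $(e,\nu)$, and let $X''$ collect column $\nu'$ of each such block. By the Cauchy--Schwarz inequality, $\omega(X)\le|X'||X''|$. So for every $\e>0$ the form
$$
\N(X,Z):=\e2^T|X'|^2+\e^{-1}2^{-T}|X''-Z''|^2
$$
satisfies (\ref{N1}). By (\ref{sums}) and (\ref{z}),
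$$
|(Dv)'|\le C2^{-T/2}a,\qquad|(Dv-D\zeta)''|\le C2^{T/2}\e_Ta .
$$
Hence $\N(Dv,D\zeta)\le C(\e+\e_T^2/\e)a^2$. We fix $\e$ small and then $T$ large, and obtain (\ref{N2}).

With $T$ fixed, (\ref{vb}) follows from $(\mathcal A2)$ and (\ref{sums}). Here we use that $2^kd\le4$ on the support of every term, and that $2^kd\ge2^{-T}$ on the support of the terms of $\zeta$. Finally, $\sum_{k,\nu}(|z_{k,\nu}|+|Dz_{k,\nu}|)\le Ca\in L^2(\Omega)$, so the series for $v$ converges in $W^{1,2}(\Omega)$.
\end{proof}

\section{\bf Construction of the minimizer}

\begin{prop}\label{main}
Let $(\Omega,\Sigma,\alpha)$ be admissible. There are $N$, an integrand $f=f_0+q_0+1$ satisfying $(\mathcal H1)$--$(\mathcal H3)$, with $f_0\ge0$ and $q_0\in\M$, and a map $u\in W^{1,2}(\Omega,\R^N)$, smooth in $\Omega\setminus\Sigma$, with the following properties.
\begin{itemize}
\item[(i)] $f_0(Du)=0$ in $\Omega\setminus\Sigma$, and $u$ is the unique minimizer of $\F$ in $u+W^{1,2}_0(\Omega,\R^N)$.
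\item[(ii)] $|Du|\sim a$ in $\Omega\setminus\Sigma$.
\item[(iii)] If $x\notin\Sigma$ and $\B_{d(x)/2}(x)\subset\Omega$, then the oscillations of $Du$ and of $u$ on this ball are at least $ca(x)$ and $ca(x)d(x)$, respectively.
\item[(iv)] If $\Sigma=\partial\Omega$ and all $\chi_k$ are supported in $\Omega$, then $u\in u_0+W^{1,2}_0(\Omega,\R^N)$ for a polynomial map $u_0$ of degree two.
\end{itemize}
\end{prop}

\begin{proof}
We construct $u$ in Steps 1--3, and show in Steps 4--6 that its gradients generate a rigid cone. Three parameters are chosen in this order: $R\ge16$ in Step 2, then $R_*\ge2R$ in Step 3, and finally $\delta>0$, with $\delta R_*$ small. The constants in the estimates of Steps 1 and 2 do not depend on them.
\medskip

{\it Step 1}: a colored covering. Choose a maximal family of points $p_i\in\Omega\setminus\Sigma$ such that the balls $\B_{r_i/4}(p_i)$ are disjoint, where $r_i:=\delta d(p_i)$. Put
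$$
\B^i_s:=\B_{sr_i}(p_i),\qquad a_i:=a(p_i),\qquad\pi_i(x):=(x-p_i)/r_i .
$$
By maximality the balls $\B_1^i$ cover $\Omega\setminus\Sigma$. On $\B^i_{R_*}$ the ratios $d/d(p_i)$ and $a/a_i$ lie in $[\frac12,2]$. Comparing volumes, we see that the balls $\B^i_2$ have overlap at most $C(n)$, that the balls $\B^i_{R_*}$ are locally finite in $\R^n\setminus\Sigma$, and that each $\B^i_{R_*}$ meets at most $C(n,R_*)$ others. We can therefore split the indices into finitely many classes $\gamma$, called colors, so that each $\B^i_{R_*}$ meets at most one ball $\B^j_{R_*}$ of each color, itself included.

Let $\theta\in C_c^\infty(\B_2)$ be nonnegative and equal to $1$ on $\B_1$. Let $g$ be smooth and positive on $\R$, with $g(s)=s$ for $s\ge1$. The functions
$$
\varrho_i:=\theta(\pi_i)\Big/g\Bigl(\sum_j\theta(\pi_j)\Bigr)
$$
add up to $1$ in $\Omega\setminus\Sigma$, and $|D\varrho_i|\le C/r_i$. Denote by $T_i$ the Taylor polynomial of first order at $p_i$. With $v,\zeta$ from Lemma \ref{jac}, set
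$$
\tilde v:=\sum_i\varrho_i\,T_iv,\qquad\zeta_\gamma:=\sum_{i\in\gamma}\varrho_i\,T_i\zeta,\qquad\tilde\zeta:=\sum_\gamma\zeta_\gamma .
$$
By (\ref{vb}), in $\Omega\setminus\Sigma$ we have $|\tilde v-v|\le C\delta^2ad$ and $|D\tilde v-Dv|+|D\tilde\zeta-D\zeta|\le C\delta a$. So, for small $\delta$,
\begin{equation}\label{N3}
\omega(D\tilde v)\ge\N(D\tilde v,D\tilde\zeta)+ca^2\qquad\mbox{in }\Omega_0 .
\end{equation}
Put $V(x):=(\tilde v(x),x)$. Let $\omega_0\in\M$ be the sum of $\omega$, acting on the first block, and a large multiple of a principal minor of the second block. Since $a$ is bounded below in $\Omega$ and bounded above on $\{d\ge d_0\}$,
\begin{equation}\label{om0}
\omega_0(DV)\ge c_0a^2,\qquad|DV|\le Ca\qquad\mbox{in }\Omega\setminus\Sigma .
\end{equation}

{\it Step 2}: flattening on one color. For $\psi\in C_c^\infty(\B_{R_*})$ we write
$$
\psi_\gamma:=\sum_{i\in\gamma}a_ir_i\,\psi(\pi_i).
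$$
This notation will be applied to three functions $\xi,\beta,h$. For each color $\gamma$ we construct a map $\eta_\gamma$ and a form $\omega_\gamma\in\M$ such that, in $\Omega\setminus\Sigma$,
\begin{equation}\label{eta}
\begin{gathered}
\omega_\gamma(D\eta_\gamma)\ge0\ \mbox{ everywhere},\qquad D\eta_\gamma=0\ \mbox{ in }\bigcup_{i\in\gamma}\B^i_2,\\
\omega_\gamma(D\eta_\gamma)\ge c_0a^2\ \mbox{ outside }\bigcup_{i\in\gamma}\B^i_{R/2}.
\end{gathered}
\end{equation}
Take $\theta_1\in C_c^\infty(\B_4)$ equal to $1$ on $\B_3$, and put
$$
V^\gamma:=V-\sum_{i\in\gamma}\theta_1(\pi_i)\bigl(V-(v(p_i),p_i)\bigr).
$$
For $i\in\gamma$ we have $DV^\gamma=0$ in $\B_3^i$, and $\omega_0(DV^\gamma)\ge-C_0a_i^2$ in $\Omega\cap\B^i_4$. Outside these balls $V^\gamma=V$.

To compensate for the negative part we use the field
$$
\xi(y):=\vartheta(|y|)\,y,\qquad\vartheta(r):=(8C_0)^{1/2}\,r^{-1/2}\,\kappa_1(r)\,\kappa_2(r/R).
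$$
Here $\kappa_1$ is smooth and nondecreasing, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$, while $\kappa_2$ is smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Let $\omega_*\in\M$ be the sum of the principal $2\times2$ minors of an $n\times n$ matrix. The eigenvalues of $D\xi$ at $|y|=r$ are $\vartheta$, with multiplicity $n-1$, and $\vartheta+r\vartheta'$. For $r\le R/4$ the latter is at least $\vartheta/2$. There $\omega_*(D\xi)\ge\vartheta^2/2$, which is at least $C_0$ if $3\le r\le4$. For $r\ge R/4$ we have $|\omega_*(D\xi)|\le C/R$. We fix $R\ge16$ so that $C/R\le c_0/8$. Then $\eta_\gamma:=(V^\gamma,\xi_\gamma)$ satisfies (\ref{eta}), with $\omega_\gamma(D\eta_\gamma):=\omega_0(DV^\gamma)+\omega_*(D\xi_\gamma)$.
\medskip

{\it Step 3}: definition of $u$. Let $\beta\in C_c^\infty(\B_R)$ equal $y_1$ on $\B_{R/2}$, and let $h\in C_c^\infty(\B_{2R})$ equal $H$ on $\B_R$. Let $w$ and $\A$ be given by Lemma \ref{bump}, and fix $R_*\ge2R$ with $\supp w\subset\B_{R_*}$. Then fix $\delta$. From now on the constants may depend on these choices. Put
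$$
u':=\bigl(H,\ \tilde v,\ (\zeta_\gamma,\eta_\gamma,\beta_\gamma,h_\gamma)_\gamma\bigr).
$$
The shape of $u'$ in $\B^i_R$ is described by a vector $\tau_i\in\R^P$, with $P$ independent of $i$. Its entries are $DH(p_i)/a_i$, $r_i/a_i$ and, for each color $\gamma$, the list
$$
1,\quad\frac{r_i}{r_j},\quad\frac{r_j}{r_i},\quad\frac{p_i-p_j}{r_j},\quad\frac{a_j}{a_i},\quad\frac{v(p_j)-v(p_i)}{a_ir_i},\quad\frac{Dv(p_j)}{a_i},\quad\frac{\zeta(p_j)}{a_ir_i},\quad\frac{D\zeta(p_j)}{a_i}.
$$
Here $j$ is the index of color $\gamma$ for which $\B^j_{R_*}$ meets $\B^i_{R_*}$. If there is no such index, the list is replaced by zeros. By (\ref{vb}) the vectors $\tau_i$ are uniformly bounded.

We have $\pi_j(p_i+r_iy)=\Pi_\gamma(y,\tau_i)$ for a polynomial map $\Pi_\gamma$ independent of $i$. Insert this in the definition of $u'$, and use $\sum_j\varrho_j=1$ to subtract $v(p_i)$ from $\tilde v$. Up to an additive constant, $u'(p_i+r_iy)/(a_ir_i)$ is then obtained from $y$ and $\tau_i$ by sums, products and compositions with the fixed smooth functions $\theta,1/g,\theta_1,\xi,\beta,h$. The formula does not depend on $i$. So there is a smooth map $\Gamma$ on $\R^n\times\R^P$ with
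\begin{equation}\label{Gamma}
Du'(x)=a_i\,\Gamma(\pi_i(x),\tau_i)\qquad\mbox{for }x\in\Omega\cap\B^i_R .
\end{equation}
The remaining components of $u$ record the vectors $\tau_i$:
$$
w_\gamma:=\sum_{i\in\gamma}a_ir_i\,\tau_i\otimes w(\pi_i),\qquad u:=\bigl(u',(w_\gamma)_\gamma\bigr).
$$
Thus $w_\gamma$ consists of $P$ blocks of the size of $w$. We let $\A$ act on each of them separately.

The map $u$ is smooth in $\R^n\setminus\Sigma$. In $\Omega\setminus\Sigma$ we have $|Du|\le Ca$, and $|Du|\ge1$ because of the component $H$. On $\B_1^i$, $i\in\gamma$, we have $h_\gamma=a_ir_iH(\pi_i)$. This proves (ii) and (iii).

Consider the map obtained from $u$ by keeping $H$, replacing $\tilde v$ by $v$ and each $V^\gamma$ by $(v,x)$, and replacing all other components by zero. In $\Omega$ it differs from $u$ by a series of smooth maps compactly supported in the balls $\B^i_{R_*}$. These maps and their gradients are bounded by $Ca$ in $\Omega$, and the balls have bounded overlap. Hence the series converges in $W^{1,2}(\Omega)$, and $u\in W^{1,2}(\Omega,\R^N)$. If $\Sigma=\partial\Omega$, the balls lie in $\Omega$, and (iv) follows from Lemma \ref{jac}.
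\medskip

{\it Step 4}: the cone. Let $K$ be the closure of $\{sDu(x): s\ge0,\ x\in\Omega\setminus\Sigma\}$. If $\psi$ is one of the components of $u$ listed above, we denote by $Z[\psi]$ the corresponding block of rows of $Z\in\R^{N\times n}$. We also put $Z[\tilde\zeta]:=\sum_\gamma Z[\zeta_\gamma]$. The forms $\omega,\omega_0,\omega_\gamma$ act on $Z$ through their respective blocks, the block $x$ of $V$ being part of $H$. Every $B\in K$ has the following properties.
\begin{itemize}
\item[(K1)] $B[H]\in L_H$ and $\omega_0(B)\ge c|B|^2$.
\smallskip
\item[(K2)] If $B[H]=\sigma DH(x)$ with $\sigma>0$ and $x\notin\Sigma$, then $B=\sigma Du(x)$. In all other cases
$$\omega(B)\ge\N(B[\tilde v],B[\tilde\zeta])+c|B|^2.$$
\item[(K3)] For each $\gamma$, either $B[\zeta_\gamma]=0$ or $B[\eta_\gamma]=0$. Moreover,
$$\omega_\gamma(B)\ge0,\qquad\omega_\gamma(B)+|B[\beta_\gamma]|^2\ge c|B|^2.$$
\item[(K4)] If $B[\beta_\gamma]\ne0$, there are $\sigma>0$, $y\in\overline\B_R$ and $\tau\in\R^P$ such that
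\begin{gather*}
B[h_\gamma]=\sigma DH(y),\qquad B[w_\gamma]=\sigma\,\tau\otimes Dw(y),\qquad B[u']=\sigma\Gamma(y,\tau),\\
\A(\Pi_{\gamma'}(y,\tau))\,B[w_{\gamma'}]=0\quad\mbox{for every color }\gamma'.
\end{gather*}
If $|y|<2$, then $B[\eta_\gamma]=0$. For each $B\ne0$ there is a color $\gamma$ with $B[\beta_\gamma]\ne0$ and $|y|\le1$.
\end{itemize}

To check them, write $B=\lim s_kDu(x_k)$. Looking at the block $H$, we may assume that $s_k\to s\ge0$ and $x_k\to x\in\overline\Omega$. Then $B[H]=sDH(x)$. If $x\notin\Sigma$, then $B=sDu(x)$. If $x\in\Sigma$, we pass to the limit in (\ref{N3}). This proves (K2). Properties (K1) and (K3) follow in the limit from (\ref{om0}), (\ref{eta}) and the definitions of $\zeta_\gamma$ and $\beta$.

If $B[\beta_\gamma]\ne0$, then for large $k$ we have $x_k\in\B_R^{i}$ for some $i=i(k)\in\gamma$. By (\ref{Gamma}) and Lemma \ref{bump}, the identities in (K4) hold for $s_kDu(x_k)$ with $\sigma=s_ka_i$, $y=\pi_i(x_k)$ and $\tau=\tau_i$. These parameters are bounded, and $s_ka_i\sim|B|$, so we can pass to the limit along a subsequence. The last two assertions follow from (\ref{eta}) and from the fact that the balls $\B_1^i$ cover $\Omega\setminus\Sigma$.

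The parameters in (K4) are determined by $B$ and $\gamma$. Indeed, $\sigma$ and $\sigma y$ are given by fixed linear functions of $B[h_\gamma]$. Since $Dw(y)\ne0$, we then have
\begin{equation}\label{tau}
\tau=\frac{B[w_\gamma]\cdot Dw(y)}{\sigma|Dw(y)|^2},
\end{equation}
where the scalar product is taken in each of the $P$ blocks. Note also that $(\mathcal R1)$ follows from (K1).
\medskip

{\it Step 5}: proof of $(\mathcal R2)$. Let $\lambda$ and $Z$ satisfy (\ref{mom}). Expanding, we get $\int q(B-tZ)\,d\lambda=0$ for all $q\in\M$. If a block $B[\psi]$ lies almost everywhere in a fixed subspace, then so does $Z[\psi]$. Therefore
\begin{equation}\label{star}
B[\psi]\mbox{ lies a.e. in a fixed positive subspace}\quad\Longrightarrow\quad B[\psi]=tZ[\psi]\ \mbox{ a.e.}
\end{equation}
If $B=0$ a.e., then $Z=0\in K$. We exclude this and distinguish two cases.

Suppose first that $Z[\zeta_\gamma]=0$ for all $\gamma$. By (K1) and (\ref{star}), $B[H]=tZ[H]$ a.e. If $Z[H]=\sigma DH(x)$ with $\sigma>0$ and $x\notin\Sigma$, then (K2) gives $B=t\sigma Du(x)$ a.e. on $\{t>0\}$, and $Z=\sigma Du(x)\in K$. Otherwise the inequality in (K2) holds a.e. By (\ref{mom}), the Cauchy--Schwarz inequality and (\ref{N1}),
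$$
\omega(Z)=\int\omega(B)\,d\lambda\ge\N(Z[\tilde v],0)+c\int|B|^2\,d\lambda>\omega(Z),
$$
which is impossible.

Suppose now that $Z[\zeta_\gamma]\ne0$ for some $\gamma$. By (K3), each minor formed with one row of the block $\zeta_\gamma$ and one row of the block $\eta_\gamma$ vanishes on $K$. By (\ref{mom}) it also vanishes at $Z$. So all rows of $Z[\eta_\gamma]$ are parallel to a nonzero row of $Z[\zeta_\gamma]$, and
$$
\int\omega_\gamma(B)\,d\lambda=\omega_\gamma(Z)=0 .
$$
By (K3), almost every $B$ either vanishes or satisfies $B[\beta_\gamma]\ne0$. In both cases $B[h_\gamma]\in L_H$, so (\ref{star}) gives $B[h_\gamma]=tZ[h_\gamma]$ a.e. For these $B$, the block $B[h_\gamma]$ vanishes only if $B=0$. Hence $Z[h_\gamma]\ne0$, and since $(t,B)\ne(0,0)$, we have $t>0$ and $B\ne0$ a.e.

We now apply (K4) to $B/t$. Its parameters $\sigma$ and $y$ are a.e. constant. So the blocks of $B[w_\gamma]$ lie in the fixed positive subspace $\ker\A(y)$, and by (\ref{star}) and (\ref{tau}) the parameter $\tau$ is a.e. constant. It follows that $B[u']/t$ is constant. A last application of (\ref{star}) shows that every $B[w_{\gamma'}]/t$ is constant. Thus $B/t=Z$ a.e., and $Z\in K$.
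\medskip

{\it Step 6}: proof of $(\mathcal R3)$. For a color $\gamma$, the formulas at the end of Step 4 define smooth functions $\sigma(Z),y(Z),\tau(Z)$ on the open conical set
$$
O_\gamma:=\{Z: Z[\beta_\gamma]\ne0,\ \sigma(Z)>0,\ |y(Z)|<2\}.
$$
By (K4) these sets cover $K\setminus\{0\}$, and the smooth $1$-homogeneous map
\begin{align*}
E_\gamma(Z):=\Bigl(&Z[\eta_\gamma],\ \ Z[h_\gamma]-\sigma DH(y),\ \ \A(y)Z[w_\gamma],\\
&Z[u']-\sigma\Gamma(y,\tau),\ \ \bigl(\A(\Pi_{\gamma'}(y,\tau))Z[w_{\gamma'}]\bigr)_{\gamma'}\Bigr)
\end{align*}
vanishes on $K\cap O_\gamma$. On the unit sphere choose smooth functions $\phi_\gamma\ge0$, supported in $O_\gamma$, whose sum is positive on $K$. Choose also a smooth $G_0\ge0$ on the sphere which vanishes exactly at the points of $K$. Let $G$ be the $2$-homogeneous extension of $G_0+\sum_\gamma\phi_\gamma|E_\gamma|^2$. Its zero set is $K$.

Let $A\in K\setminus\{0\}$. The cone $S_A$ is closed. Indeed, let $X_k=B_k-t_kA\to X$. If $t_k$ is bounded along a subsequence, then $X$ has the same form. If $t_k\to\infty$, then $G(A+X_k/t_k)=0$ implies $X\in\ker D^2G(A)$.

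Choose $\gamma$ with $\phi_\gamma(A/|A|)>0$, and let $\sigma,y,\tau$ be the parameters of $A$. Then $A[\eta_\gamma]=0$ and $\ker D^2G(A)\subset\ker DE_\gamma(A)$. We call $X\in S_A$ a chord if $X=B-tA$, and a tangent if $X\in\ker D^2G(A)$. For a tangent we denote by $\dot\sigma,\dot y,\dot\tau$ the derivatives of the parameters at $A$ in the direction $X$. We apply Lemma \ref{pos} repeatedly, each time passing to a smaller closed cone.

(a) For a chord $\omega_\gamma(X)=\omega_\gamma(B)\ge0$, and for a tangent $X[\eta_\gamma]=0$. So we may restrict to $\omega_\gamma(X)=0$. By (K3), the remaining chords have $B=0$ or $B[\beta_\gamma]\ne0$.

(b) Now $X[h_\gamma]\in L_H$ for both kinds of vectors, so we may restrict to $X[h_\gamma]=0$. For a tangent this gives $\dot\sigma=0$ and $\dot y=0$. For a nonzero chord it gives $t>0$ and $B\ne0$, and the first two parameters of $B$ are $t\sigma$ and $y$.

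(c) Now $\A(y)X[w_\gamma]=0$, so we may restrict to $X[w_\gamma]=0$. By (\ref{tau}), we then have $\dot\tau=0$ for a tangent, and for a nonzero chord the third parameter of $B$ is $\tau$.

(d) Now $X[u']=0$, and every block of every $X[w_{\gamma'}]$ lies in the positive subspace $\ker\A(\Pi_{\gamma'}(y,\tau))$. So the remaining cone is positive.

Hence $S_A$ is positive, and $K$ is rigid.
\medskip

{\it Step 7}: conclusion. Let $f=f_0+q_0+1$ be given by Proposition \ref{integrand}. Since $Du\in K$ and $|Du|\ge1$, we have $f_0(Du)=0$ in $\Omega\setminus\Sigma$. The integral of $q_0$ is constant on $u+W_0^{1,2}(\Omega,\R^N)$, so $u$ is a minimizer.

Any other minimizer $\bar u$ in this class satisfies $f_0(D\bar u)=0$, and so $D\bar u\in K$ a.e. By (K1), $(D\bar u-Du)[H]$ takes values in the positive subspace $L_H$. All its $2\times2$ minors have integral zero, so it vanishes. Thus $D\bar u(x)[H]=DH(x)$ a.e., and (K2) gives $D\bar u=Du$. This proves (i).
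\end{proof}

\section{\bf Singular sets}

\noindent
We begin with the boundary.

\begin{thm}\label{boundary}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain with smooth boundary, and let $0\le\alpha<\frac12$. There are $N$, an integrand $f$ satisfying $(\mathcal H1)$--$(\mathcal H3)$, and a polynomial map $u_0$ of degree two such that $\F$ has a unique minimizer $u$ in $u_0+W^{1,2}_0(\Omega,\R^N)$, and
$$
u\in C^\infty(\Omega,\R^N),\qquad|Du|\sim\dist(\cdot,\partial\Omega)^{-\alpha},\qquad\mbox{no point of }\partial\Omega\mbox{ is regular}.
$$
For $\alpha=0$ the minimizer is Lipschitz continuous on $\overline\Omega$.
\end{thm}

\begin{proof}
Let $\Sigma:=\partial\Omega$. Then $a\in L^2(\Omega)$, and on the side of $\Omega$ the function $d$ is smooth near $\Sigma$, up to $\Sigma$. Choose $\kappa\in C_c^\infty(\frac12,2)$ with $\sum_{k\in\mathbb Z}\kappa(2^ks)=1$ for $s>0$, and $\tilde\kappa\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$. For a large $k_0$ and $k\ge k_0$ put
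$$
Y_k:=\kappa(2^kd)\,d^{1-2\alpha}Dd,\qquad\chi_k:=\tilde\kappa(2^kd)\qquad\mbox{in }\Omega .
$$
Outside $\Omega$, and for $k<k_0$, let both vanish. Conditions $(\mathcal A1)$ and $(\mathcal A2)$ are clear. In $\Omega$, close to $\partial\Omega$,
$$
\sum_k\dive Y_k=d^{-2\alpha}(1-2\alpha+d\,\Delta d)\ge ca^2 .
$$
So Proposition \ref{main} applies, including (iv). By (iii), the oscillation of $Du$ on $\Omega\cap\B_r(x_0)$ is bounded below by a positive constant, for every $x_0\in\partial\Omega$ and every $r>0$. Hence $x_0$ is not regular.
\end{proof}

\begin{remark}
For $\alpha=0$ the growth exponent may be any $p\ge2$. It suffices to add to $f$ a smooth convex function which is nonnegative, vanishes on a ball containing the range of $Du$, and has Hessian comparable to $|Z|^{p-2}I$ at infinity.
\end{remark}

\begin{thm}\label{interior}
Let $\Sigma\subset\Omega$ be compact and nonempty, and let $\alpha>0$. The following are equivalent:
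\begin{itemize}
\item[(i)] $\dim_A\Sigma<n-2\alpha$;
\item[(ii)] there are $N$, an integrand satisfying $(\mathcal H1)$--$(\mathcal H3)$, a minimizer $u$ with $\Sigma_u=\Sigma$, and $r_0>0$, such that
\begin{equation}\label{rate}
\fint_{\B_r(x)}|Du|^2\,dy\sim r^{-2\alpha}\qquad\mbox{for }x\in\Sigma,\ 0<r<r_0 .
\end{equation}
\end{itemize}
If they hold, $u$ can be chosen to be the unique minimizer for its boundary values, smooth in $\Omega\setminus\Sigma$, and such that $|Du|\sim\dist(\cdot,\Sigma)^{-\alpha}$.
\end{thm}

\begin{proof}
Assume (i), so that (\ref{vol}) holds with some $\kappa>2\alpha$. Then $|\Sigma|=0$, $a\in L^2(\Omega)$, and $\fint_{\B_r(x)}a^2\sim r^{-2\alpha}$ for $x\in\Sigma$. By Proposition \ref{main}, assertion (ii) and the final statement follow once we show that $(\Omega,\Sigma,\alpha)$ is admissible.

Let $\phi\in C_c^\infty(\B_1)$ be nonnegative with integral one, and let $\phi_k:=2^{kn}\phi(2^k\cdot)$. Since $\phi_1-\phi_0$ has integral zero, it equals $\dive\Theta$ for some $\Theta\in C_c^\infty(\B_1,\R^n)$. Then $\Theta_k:=2^{k(n-1)}\Theta(2^k\cdot)$ has divergence $\phi_{k+1}-\phi_k$. For $j\ge1$ and $k\ge0$ put
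$$
g_j:=2^{2\alpha j}\,\mathbf 1_{\{d<2^{1-j}\}},\qquad Y_k:=\Theta_k*\sum_{j>k}g_j .
$$
By (\ref{vol}), for every $x\in\R^n$,
$$
\fint_{\B_{2^{-k}}(x)}\sum_{j>k}g_j\le C\sum_{j>k}2^{2\alpha j}2^{\kappa(k-j)}\le C2^{2\alpha k}.
$$
This gives the bounds on $Y_k$ in $(\mathcal A2)$. Also $\supp Y_k\subset\{d\le2^{1-k}\}$, so standard cut-offs $\chi_k$ satisfy $(\mathcal A1)$ and $(\mathcal A2)$. Finally,
$$
\sum_{k<l}\dive Y_k=\sum_{j\ge1}(\phi_{\min\{j,l\}}-\phi_0)*g_j\ge\sum_{j\le l}\phi_j*g_j-C,
$$
and $\phi_j*g_j=2^{2\alpha j}$ on $\{d<2^{-j}\}$. Letting $l\to\infty$, we get $\sum_k\dive Y_k\ge ca^2-C$ on $\{0<d<\frac12\}$. Since $\alpha>0$, this gives $(\mathcal A3)$.

Conversely, assume (ii). Let $x\in\Sigma$, let $0<\rho\le r$ with $r$ small, and let $x_1,\dots,x_m$ be points of $\Sigma\cap\B_r(x)$ at mutual distance at least $\rho$. We use (\ref{rate}) and Jensen's inequality on the disjoint balls $\B_{\rho/2}(x_i)$, and then Theorem \ref{known}(iii) and (\ref{rate}) on $\B_{4r}(x)$. This gives
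$$
m\,\rho^{n-2\alpha s}\le C\int_{\B_{2r}(x)}|Du|^{2s}\,dy\le Cr^{n-2\alpha s}.
$$
As $\Sigma$ is compact, it follows that $\dim_A\Sigma\le n-2\alpha s<n-2\alpha$.
\end{proof}

\begin{cor}\label{cons}
Within the class of integrands satisfying $(\mathcal H1)$--$(\mathcal H3)$, with $N$ arbitrary, the following hold.
\begin{itemize}
\item[(i)] Every uniformly porous compact subset of $\Omega$ is the singular set of a minimizer.
\item[(ii)] If $n=2$, then for every $p>2$ and every $0<\mu\le1$ there is a minimizer which belongs neither to $W^{1,p}_{loc}(\Omega)$ nor to $C^{0,\mu}_{loc}(\Omega)$.
\item[(iii)] If $n\ge3$ and $\Sigma\subset\Omega$ is compact with $\dim_A\Sigma<n-2$, there is a minimizer which is smooth outside $\Sigma$ and unbounded near each point of $\Sigma$.
\end{itemize}
\end{cor}

\begin{proof}
We use the minimizers constructed in Theorem \ref{interior}, together with Proposition \ref{main}(iii). For (i) take $\alpha$ small. For (ii) let $\Sigma$ be a point and take $\alpha<1$ close to $1$. For (iii) take $\alpha>1$ close to $1$.
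\end{proof}

\noindent
The fields in the proof of Theorem \ref{boundary} can be used on both sides of a smooth closed hypersurface contained in $\Omega$. With $\alpha=0$ they show that such a hypersurface is the singular set of a Lipschitz minimizer. Nevertheless, unbounded gradients cannot be avoided in Corollary \ref{cons}(i). Let $\mathfrak C$ be the ternary Cantor set and let $\B'$ be a ball in $\R^{n-1}$. The set $\overline{\B'}\times\mathfrak C$ is uniformly porous.

\begin{thm}\label{lipschitz}
Let $f$ satisfy $(\mathcal H1)$--$(\mathcal H3)$ and let $u$ be a Lipschitz minimizer. Then $\Sigma_u$ does not contain $\B'\times\mathfrak C$.
\end{thm}

\begin{proof}
Suppose that it does. Let $\mu$ be the product of Lebesgue measure on $\R^{n-1}$ and the Cantor measure on $\mathfrak C$. The gradient $D'u$ in the first $n-1$ variables exists $\mu$-a.e. Let $(x',t)\in\B'\times\mathfrak C$ be a Lebesgue point of $D'u$ with respect to $\mu$, with value $A'$. Let $[t_j,t_j+3^{-j}]$ be the interval of generation $j$ in the construction of $\mathfrak C$ that contains $t$, and put
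$$
u_j(y',s):=3^j\bigl(u(x'+3^{-j}y',\,t_j+3^{-j}s)-u(x',t_j)\bigr).
$$
A subsequence converges locally uniformly to a Lipschitz map $u_\infty$ on $\R^n$.

This map is minimizing with respect to compactly supported Lipschitz variations $\xi$. To see this, work in a ball containing $\supp\xi$, and compare $u_j$ with $u_j+\theta(u_\infty+\xi-u_j)$ for a cut-off $\theta$. Then let $j\to\infty$, using lower semicontinuity, and let the set $\{\theta=1\}$ exhaust the ball.

Since $\mu$ is doubling, $D'u_j\to A'$ in $L^1_{loc}(\mu)$. Integrating by parts in $y'$ and using continuity, we find
$$
u_\infty(y',s)=A'y'+u_\infty(0,s)\qquad\mbox{for all }s\in\mathfrak C .
$$
Let $I$ be a component of $[0,1]\setminus\mathfrak C$. There is then an affine map $\ell$ such that $z:=u_\infty-\ell$ vanishes on both faces of the slab $\R^{n-1}\times I$. We claim that $z=0$ in this slab. Put
$$
S_k:=\{|y'|<k\}\times I,\qquad e(k):=\int_{S_k}|Dz|^2,\qquad f_\ell(X):=f(D\ell+X)-f(D\ell)-Df(D\ell)X .
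$$
Then $|f_\ell(X)|\le C|X|^2$. Let $\theta(y')$ be a cut-off which equals $1$ for $|y'|\le k$ and $0$ for $|y'|\ge k+1$, with $|D\theta|\le2$. By Poincar\'e's inequality in the variable $s$, the integral of $|z|^2$ over $S_{k+1}\setminus S_k$ is at most $C(e(k+1)-e(k))$. Using (\ref{sqc}) and then minimality, we obtain
\begin{align*}
\e\,e(k)&\le\int_{S_{k+1}}f_\ell(D(\theta z))\le\int_{S_{k+1}}f_\ell(Dz)+C\bigl(e(k+1)-e(k)\bigr)\\
&\le\int_{S_{k+1}}f_\ell\bigl(D((1-\theta)z)\bigr)+C\bigl(e(k+1)-e(k)\bigr)\le C\bigl(e(k+1)-e(k)\bigr).
\end{align*}
So $e(k+1)\ge(1+c)e(k)$. Since $e(k)\le Ck^{n-1}$, this forces $e\equiv0$, which proves the claim.

Consequently $u_\infty(y',s)=A'y'+g(s)$ for all $s\in[0,1]$, with $g$ Lipschitz. By the Euler--Lagrange system, $Df(Du_\infty)e_n$ is constant for $0<s<1$. Since $f$ is strictly convex as a function of the last column, $g'$ is constant. Thus $u_\infty$ is affine in $\R^{n-1}\times(0,1)$. By Theorem \ref{known}(i) and (ii), the point $(0,\frac13)$ is regular for $u_j$ when $j$ is large. But it corresponds to a point of $\B'\times\mathfrak C$, a contradiction.
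\end{proof}

\noindent
We end with asymptotically quasiconvex functionals. As in \cite{SS} and \cite{ILV}, let $\mathcal R(u)$ be the set of points of $\Omega$ near which $u$ is Lipschitz. The integrand below satisfies all the assumptions of \cite{ILV} with $\varphi(t)=t^2$. Hence the density of $\mathcal R(u)$ proved there cannot be improved in any dimension $n\ge2$. The argument, by rescaled copies of one singularity, is in the spirit of the example in \cite{SS}.

\begin{cor}\label{asymptotic}
For each $n\ge2$ there are $N$ and a smooth integrand $\tilde f$, equal outside a ball to one satisfying $(\mathcal H1)$--$(\mathcal H3)$, with the following property. For every nonempty nowhere dense compact set $S\subset\Omega$, there is a minimizer $u\in W^{1,2}_0(\Omega,\R^N)$ of $\int_\Omega\tilde f(Du)\,dx$ such that $\Omega\setminus\mathcal R(u)$ is the union of $S$ and a countable set.
\end{cor}

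\begin{proof}
By the proof of Theorem \ref{interior}, the triple $(\B_1,\{0\},\frac12)$ is admissible. Let $u_*$ and $f=f_0+q_0+1$ be given by Proposition \ref{main}. Put $\psi:=\theta u_*$, where $\theta\in C_c^\infty(\B_1)$ equals $1$ on $\B_{1/2}$, and let $L$ bound $|D\psi|$ outside $\B_{1/2}$. Let $\kappa\ge0$ be smooth, equal to $0$ on $[0,L+1]$ and to $1$ on $[L+2,\infty)$. Set
$$
\tilde f_0(Z):=\kappa(|Z|)f_0(Z),\qquad\tilde f:=\tilde f_0+q_0+1 .
$$
Then $\tilde f_0\ge0$ and $\tilde f_0(D\psi)=0$ a.e. in $\R^n$.

Since $S$ is nowhere dense, there is a sequence of distinct points $x_j\in\Omega\setminus S$ whose set of accumulation points is $S$. Choose disjoint balls $\B_{\rho_j}(x_j)\subset\Omega\setminus S$, and put
$$
u(x):=\sum_j\rho_j\,\psi\Bigl(\frac{x-x_j}{\rho_j}\Bigr).
$$
The series converges in $W^{1,2}_0(\Omega,\R^N)$, and $\tilde f_0(Du)=0$ a.e. So $u$ is a minimizer. Its gradient is unbounded near each $x_j$, and $u$ is smooth outside the closed set $S\cup\{x_j: j\ge1\}$. This set is therefore $\Omega\setminus\mathcal R(u)$.
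\end{proof}

\end{document}
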